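# Conformal dimension and its attainment for non-equiregular sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Ahlfors regular conformal dimension of every closed smooth sub-Riemannian manifold. Neither equiregularity, constant rank nor analyticity is assumed. The dimension is a rational number, computed from the normalizers of a compact family of graded subalgebras of a free nilpotent Lie algebra.

We also solve the attainment problem in this class, and we characterize the manifolds that are quasisymmetric to an Ahlfors regular Loewner space. When a minimizing metric exists, we give a formula for it up to bi-Lipschitz equivalence.

As consequences, every closed sub-Riemannian surface is quasisymmetric to a Riemannian one, a plane field with a Martinet point never attains its conformal dimension, and every rational number at least $3$ is the conformal dimension of an analytic structure on the three-torus.

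**Keywords:** Hörmander vector fields; conformal dimension; quasisymmetric map; Loewner space.

**MSC 2020:** 30L10, 53C17, 22E25, 28A78.

## 1. Introduction

### 1.1. Overview and motivation

Two metrics $d,D$ on a set $M$ are quasisymmetrically equivalent if there is a homeomorphism $\zeta$ of $[0,\infty)$ such that
$$
\frac{D(x,y)}{D(x,z)}\le \zeta\Big(\frac{d(x,y)}{d(x,z)}\Big)\qquad\text{for all distinct }x,y,z\in M .
$$
The metric $D$ is Ahlfors $p$-regular if some Borel measure gives mass comparable to $r^p$ to every $D$-ball of radius $r\le\operatorname{diam}_DM$. Let $\mathcal A(M)$ be the set of $p$ for which $d$ is quasisymmetrically equivalent to an Ahlfors $p$-regular metric. The Ahlfors regular conformal dimension is
$$
\operatorname{Cdim}M:=\inf\mathcal A(M).
$$
It is *attained* if it belongs to $\mathcal A(M)$. This invariant, a variant of one introduced by Pansu [Pa], is due to Bourdon and Pajot [BP]; see [MT] for a survey.

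The two basic problems are to compute $\operatorname{Cdim}M$ and to decide whether it is attained. The second is closely tied to uniformization: Bonk and Kleiner [BK2] showed that attainment for a hyperbolic group with boundary $S^2$ gives the conclusion of Cannon's conjecture. The dimension can be described as a critical exponent of combinatorial moduli [KL, CP], but this description seldom yields its value.

Recent work on attainment concerns Laakso-type fractals [AE1, AER], products of carpets [AE2], and the Sierpiński carpet itself [CJQ]. Anttila and Eriksson-Bique [AE2] ask for more varied examples, manifolds among them, for which attainment can be decided.

Sub-Riemannian manifolds were among the first spaces to which these notions were applied. In the equiregular case the Carnot–Carathéodory metric is itself Ahlfors regular and realizes the conformal dimension [Pa, Ty]. At singular points this picture breaks down. Volume growth depends on both center and radius, and the Hausdorff measure of a ball can be infinite, as it is in the Martinet space [GJ]. To our knowledge, earlier results in the singular case concern Grushin-type models:

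- Meyerson [Me] and Ackermann [Ac] gave explicit quasisymmetric maps from Grushin planes to $\mathbb R^2$.
- Wu [Wu] studied quasisymmetric parametrizations of a family of higher-dimensional Grushin spaces.
- Romney [Ro] treated conformal deformations of $\mathbb R^n$ by a power of the distance to a closed set, under a Hölder condition.

These arguments use an explicit formula for the metric. A general structure has no such formula, and its singular set need not be stratified.

We solve both problems for all closed smooth sub-Riemannian manifolds. The answer is expressed through the dilation-invariant blow-ups of $M$. Each of them contains a distinguished graded group, which we call its spine. The conformal dimension of $M$ is the largest conformal dimension of a spine. It is attained exactly when no spine of that dimension is a proper subset of its blow-up.

### 1.2. Main results

Throughout the paper we assume the following.

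**Condition (H).** $M$ is a closed connected smooth manifold of dimension $n\ge2$, and $X_1,\dots,X_m$ are smooth vector fields whose commutators of length at most $s$ span $T_xM$ at every point $x$.

Let $d$ be the associated Carnot–Carathéodory distance. Let $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ be the free nilpotent Lie algebra of step $s$ on generators $e_1,\dots,e_m$, with dilations $\delta_t$. Let $\beta$ be the linear map that sends each commutator of the $e_i$ of length at most $s$ to the same commutator of the $X_i$. For $x\in M$ and $r>0$, put
$$
\mathfrak k_{x,r}:=\{v\in\mathfrak g\mid \beta(\delta_rv)(x)=0\}.
$$
This is a point of the Grassmannian $\mathrm{Gr}$ of subspaces of codimension $n$ in $\mathfrak g$.

**Definition 1.1.** Let $\mathcal K\subset\mathrm{Gr}$ be the set of all limits of sequences $\mathfrak k_{x_j,r_j}$ with $r_j\to0$. Let $\mathcal K_0$ be the set of graded, that is dilation-invariant, elements of $\mathcal K$.

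The elements of $\mathcal K$ are subalgebras. By a theorem of Mohsen [Mo], they describe all blow-ups of $M$ with moving base point. The nilpotent approximation at $x$ corresponds to $\lim_{r\to0}\mathfrak k_{x,r}\in\mathcal K_0$.

**Definition 1.2.** Let $\mathfrak h\in\mathrm{Gr}$ be a graded subalgebra with normalizer $\mathfrak n(\mathfrak h)$. Since $\mathfrak g$ is nilpotent, the graded algebra $\mathfrak n(\mathfrak h)/\mathfrak h=\bigoplus_i\mathfrak s_i$ is nonzero. Set
$$
Q(\mathfrak h):=\sum_i i\dim\mathfrak s_i,\qquad w(\mathfrak h):=\min\{i\mid\mathfrak s_i\ne0\},\qquad c(\mathfrak h):=\frac{Q(\mathfrak h)}{w(\mathfrak h)} .
$$
We call $\mathfrak h$ *regular* if it is an ideal, and *singular* otherwise. Let $c_{\rm reg}$ and $c_{\rm sing}$ be the maxima of $c$ over the regular and the singular elements of $\mathcal K_0$, respectively, with $\max\varnothing=0$.

The function $c$ takes finitely many values. For regular $\mathfrak h$, the quotient $\mathfrak g/\mathfrak h$ is a Carnot algebra, $w(\mathfrak h)=1$, and $c(\mathfrak h)$ is its homogeneous dimension. Regular elements of $\mathcal K_0$ always exist, by Lemma 3.2.

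**Theorem 1.1.** *Under condition (H),*
$$
\mathcal A(M)=\{p\mid p\ge c_{\rm reg}\ \text{ and }\ p>c_{\rm sing}\}.
$$
*Hence $\operatorname{Cdim}M=\max\{c_{\rm reg},c_{\rm sing}\}$ is rational. It is attained if and only if $c_{\rm sing}<c_{\rm reg}$, and in that case it is an integer.*

**Remark 1.1.** A porous subset of full conformal dimension prevents attainment; see [AE1, Proposition 2.9]. The spine of a singular $\mathfrak h$ is porous, and its conformal dimension is $c(\mathfrak h)$ by Pansu's formula [Pa]. Theorem 1.1 shows that under (H) such subsets of blow-ups are the only obstruction.

An Ahlfors $p$-regular space is *$p$-Loewner* if the $p$-modulus of the curves joining two disjoint nondegenerate continua $E,F$ is bounded below by a positive nonincreasing function of $\operatorname{dist}(E,F)/\min\{\operatorname{diam}E,\operatorname{diam}F\}$. This is the setting of the quasiconformal theory of Heinonen and Koskela [HK].

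**Theorem 1.2.** *Under condition (H), $(M,d)$ is quasisymmetric to an Ahlfors $p$-regular $p$-Loewner space if and only if $c_{\rm sing}<p$ and $c(\mathfrak h)=p$ for every regular $\mathfrak h\in\mathcal K_0$.*

In dimensions two and three we obtain the following consequences.

**Corollary 1.1.** *If $n=2$, then $(M,d)$ is quasisymmetric to a Riemannian surface.*

**Corollary 1.2.** *Suppose that $n=3$ and that the $X_i$ span a plane field having a Martinet point, that is, a point with growth vector $(2,2,3)$. Then the conformal dimension of $(M,d)$ is not attained.*

### 1.3. Some examples

All four examples live on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. They are verified in Section 6.2.

**Example 1.1.** The Martinet-type fields $X_1=\partial_1$, $X_2=\partial_2+\cos x_1\,\partial_3$ have $c_{\rm reg}=c_{\rm sing}=4$. Thus $\mathcal A(M)=(4,\infty)$.

**Example 1.2.** For integers $2\le a_1\le a_2$, consider the Grushin-type fields
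$$
X_1=\partial_1,\qquad X_2=(\sin x_1)^{a_1-1}\partial_2,\qquad X_3=(\sin x_1)^{a_2-1}\partial_3 .
$$
Then $\operatorname{Cdim}M=\max\{3,\,1+a_2/a_1\}$, and it is attained exactly when $a_2<2a_1$. In particular, every rational number at least $3$ occurs.

**Example 1.3.** Let $X_1=\partial_1$ and $X_2=\cos\psi\,\partial_2+\sin\psi\,\partial_3$, where $\psi=x_1-\sin x_1\cos x_2$. This plane field is contact except along two circles. Here $c_{\rm reg}=4$ and $c_{\rm sing}=1$, and $M$ is quasisymmetric to a $4$-Loewner space.

**Example 1.4.** The fields $X_1=\partial_1$, $X_2=\partial_2+\sin x_1\,\partial_3$, $X_3=\sin^2x_1\,\partial_3$ are Riemannian on a dense open set. Nevertheless $\mathcal A(M)=[4,\infty)$. The conformal dimension is attained, but not by any Loewner metric.

### 1.4. Outline of the proofs

The necessity part of Theorem 1.1 is a length–volume estimate on the spine, in the manner of [Pa].

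For sufficiency we prescribe the new size of the ball $B(x,r)$ by
$$
\rho(x,r)=\exp\int_1^r\alpha(\mathfrak k_{x,t})\,\frac{dt}{t},
$$
where $\alpha$ is a smooth function on $\mathrm{Gr}$. Near the spine of $\mathfrak h$, this raises distances to the power $\alpha(\mathfrak h)$. The inequality $\alpha(\mathfrak h)<w(\mathfrak h)$ rules out shortcuts along the spine. The inequality $p\,\alpha(\mathfrak h)>Q(\mathfrak h)$ makes the new $p$-dimensional mass near the spine summable. Although the spine varies discontinuously with $\mathfrak h$, the invariants $Q$ and $w$ are semicontinuous in the directions that allow a smooth choice of $\alpha$.

An induction on the order of volume growth turns these two inequalities into estimates for all balls. No stratification of $M$ is needed. The passage from prescribed sizes of balls to a metric, through an infimum over chains, is standard; compare [KL, CP].

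### 1.5. Organization of the paper

Section 2 describes the blow-ups of $M$, and Section 3 studies their spines. Sections 4 and 5 prove the two inclusions in Theorem 1.1. Section 6 contains the proofs of Theorem 1.2 and the corollaries.

### 1.6. Notation and terminology

We rescale the fields so that $\operatorname{diam}(M,d)=1$; this does not change $\mathcal K$. We fix Riemannian metrics on $M$ and $\mathrm{Gr}$, and write $|E|$ for the volume of $E\subset M$. Open and closed $d$-balls are denoted by $B(x,r)$ and $\overline B(x,r)$. A set is $t$-separated if its distinct points are at distance at least $t$. The symbols $\lesssim$ and $\approx$ denote inequalities up to constants independent of the points and radii involved.

## 2. Preliminaries

### 2.1. Weights and model spaces

Choose an inner product on $\mathfrak g$ for which the layers are orthogonal and the $e_i$ are orthonormal. Then $\bigwedge^n\mathfrak g^*$ is the orthogonal sum of the spaces $W_q$ on which $\delta_t^*$ acts by $t^q$. For $\mathfrak k\in\mathrm{Gr}$, let $\omega(\mathfrak k)$ be the unit $n$-form with kernel $\mathfrak k$, defined up to sign. Let $\omega_q(\mathfrak k)$ be its component in $W_q$, and put
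$$
\nu(\mathfrak k):=\sum_q q\,|\omega_q(\mathfrak k)|^2,\qquad \theta_q(\mathfrak k):=\Big(\sum_{i>q}|\omega_i(\mathfrak k)|^2\Big)^{1/2}.
$$

The form $\omega(\delta_t^{-1}\mathfrak k)$ is proportional to $\sum_it^i\omega_i(\mathfrak k)$. This has three consequences.

- The function $t\mapsto\theta_q(\delta_t^{-1}\mathfrak k)$ is nondecreasing.
- As $t\to0$, $\delta_t^{-1}\mathfrak k$ tends to the kernel of the lowest nonzero component of $\omega(\mathfrak k)$.
- The space $\mathfrak k$ is graded exactly when $\omega(\mathfrak k)$ lies in a single $W_q$. In that case $q=\nu(\mathfrak k)=\sum_i i\dim(\mathfrak g_i/\mathfrak k\cap\mathfrak g_i)$.

In particular, $\nu(\mathfrak h)=c(\mathfrak h)$ for regular $\mathfrak h$.

Let $G=\exp\mathfrak g$, with the left-invariant Carnot–Carathéodory distance $d_G$ defined by the $e_i$. A subalgebra $\mathfrak k\in\mathrm{Gr}$ determines the *model*
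$$
Y_{\mathfrak k}:=K\backslash G,\qquad K=\exp\mathfrak k,
$$
with base point $o=K$ and the quotient distance, again denoted by $d$. It is a proper geodesic space. For $y=Kg$, set
$$
\mathfrak k_y:=\operatorname{Ad}(g^{-1})\mathfrak k,\qquad \mathfrak k_{y,t}:=\delta_t^{-1}\mathfrak k_y,\qquad \omega(y):=\operatorname{Ad}(g)^*\omega(\mathfrak k)=\sum_i\omega_i(y).
$$
The form $\omega(y)$ has kernel $\mathfrak k_y$. It is well defined because $K$ acts unipotently on $\mathfrak g/\mathfrak k$.

Moving the base point to $y$ identifies $Y_{\mathfrak k}$ isometrically with $Y_{\mathfrak k_y}$. The dilation $\delta_t$ maps $Y_{\mathfrak k}$ onto $Y_{\delta_t\mathfrak k}$ and multiplies distances by $t$.

**Lemma 2.1.** *Let $\mathfrak k\in\mathrm{Gr}$ be a subalgebra with $\theta_q(\mathfrak k)=0$. Then $\omega_i(y)=0$ for $i>q$ and $\omega_q(y)=\omega_q(\mathfrak k)$, for every $y\in Y_{\mathfrak k}$. Consequently, conjugate graded subalgebras are equal, and a graded subalgebra $\mathfrak h$ is regular if and only if $\omega_i(y)\equiv0$ on $Y_{\mathfrak h}$ for all $i<\nu(\mathfrak h)$.*

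*Proof.* The map $\operatorname{Ad}(g)-I$ raises degrees. Hence $\operatorname{Ad}(g)^*-I$ maps $W_i$ into $\bigoplus_{l<i}W_l$. ∎

### 2.2. Scaling charts and blow-ups

Let $\omega_x=\sum_q\omega_{x,q}$ be the pullback of a unit volume form on $T_xM$ by $v\mapsto\beta(v)(x)$. Put
$$
\Lambda(x,r):=\Big(\sum_q r^{2q}|\omega_{x,q}|^2\Big)^{1/2}.
$$
Then $\omega(\mathfrak k_{x,r})=\pm\Lambda(x,r)^{-1}\sum_qr^q\omega_{x,q}$, and therefore
$$
r\,\partial_r\log\Lambda(x,r)=\nu(\mathfrak k_{x,r}).\tag{2.1}
$$

We use the following known results.

**Proposition 2.1** (Nagel–Stein–Wainger [NSW], Street [St], Jerison [Je]). *Assume (H).*

1. *For $0<r\le1$ we have $|B(x,r)|\approx\Lambda(x,r)$. In particular, the volume is doubling.*
2. *There are $\kappa,r_0>0$ with the following property. For $x\in M$ and $r\le r_0$, there is a smooth embedding $\Psi=\Psi_{x,r}$ of the unit ball $\mathbb B\subset\mathbb R^n$ such that $\Psi(0)=x$ and $B(x,\kappa r)\subset\Psi(\mathbb B)\subset B(x,r/\kappa)$. The fields $V_{x,r}(v):=\Psi^*\beta(\delta_rv)$, $|v|\le1$, are bounded in every $C^l(\mathbb B)$, and the maps $v\mapsto V_{x,r}(v)(\xi)$ have bounded right inverses. These bounds are uniform in $x$, $r$ and $\xi\in\mathbb B$.*
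3. *For each ball $B$ of radius $r$ and each $d$-Lipschitz function $u$ with mean $u_B$ on $B$, we have $\int_B|u-u_B|\lesssim r\int_B|Xu|$.*

**Lemma 2.2.** *For $x,y\in M$ and $0<r\le1$, we have $\operatorname{dist}(\mathfrak k_{x,r},\mathfrak k_{y,r})\lesssim d(x,y)/r$.*

*Proof.* The estimate is clear if $r\ge r_0$ or $d(x,y)\ge\kappa r$. Otherwise a geodesic from $x$ to $y$ lies in the chart $\Psi_{x,r}$, where it has Euclidean length $\lesssim d(x,y)/r$. The space $\mathfrak k_{\Psi(\xi),r}$ is the kernel of $v\mapsto V_{x,r}(v)(\xi)$, so it is a uniformly Lipschitz function of $\xi$. ∎

The next proposition is essentially Mohsen's theorem [Mo]. We include a proof of the version that we need.

**Proposition 2.2.** *Suppose that $r_j\to0$ and $\mathfrak k_{x_j,r_j}\to\mathfrak k$. Then $\mathfrak k$ is a subalgebra. For each $R\ge1$ there are, along a subsequence, maps $\phi_j:\overline B(x_j,Rr_j)\to Y_{\mathfrak k}$ with $\phi_j(x_j)=o$ such that:*

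1. *$\sup_{y,z}|d(\phi_j(y),\phi_j(z))-d(y,z)/r_j|\to0$;*
2. *each point of $B(o,R)$ is the limit of a sequence $\phi_j(y_j)$;*
3. *$\sup_y\operatorname{dist}(\mathfrak k_{y,r_j},\mathfrak k_{\phi_j(y)})\to0$.*

*Proof.* Let $v\in\mathfrak g_i$ and $v'\in\mathfrak g_l$. If $i+l\le s$, then $[\beta v,\beta v']=\beta[v,v']$. If $i+l>s$, then $[v,v']=0$, and by (H) the field $[\beta v,\beta v']$ is a combination, with smooth coefficients, of commutators of length at most $s$. In both cases,
$$
[V_{x,r}(v),V_{x,r}(v')]=V_{x,r}([v,v'])+O(r).
$$

Fix $L\ge1$. A subsequence of $V_{x_j,Lr_j}$ converges in $C^\infty_{\rm loc}(\mathbb B)$ to a transitive Lie algebra action $V$ of $\mathfrak g$. Its isotropy algebra at $0$ is $\mathfrak k'=\delta_L^{-1}\mathfrak k$. Hence $\mathfrak k$ is a subalgebra.

For small $v\in(\mathfrak k')^\perp$, the correspondence
$$
\Theta:\ \exp(V(v))(0)\longmapsto K'\exp v
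$$
is the usual local isomorphism between $V$ and the action of $\mathfrak g$ on $Y_{\mathfrak k'}$. Both sides are charts on a ball in $(\mathfrak k')^\perp$ whose radius does not depend on $L$. On the left, this follows from the uniform bounds in Proposition 2.1(2). On the right, it follows from $K'=\exp\mathfrak k'$ and the estimate
$$
\log(e^ve^{-v'})=v-v'+O\big((|v|+|v'|)\,|v-v'|\big).
$$
Thus $\Theta$ is an isometry between the Carnot–Carathéodory balls of some radius $\kappa'>0$ independent of $L$.

Carnot–Carathéodory distances converge locally uniformly when a Hörmander system is approximated in $C^\infty$; see [ALN]. Taking $L\ge2R/\kappa'$ and $\phi_j=\delta_L\circ\Theta\circ\Psi_{x_j,Lr_j}^{-1}$ therefore gives (1) and (2). Assertion (3) follows from the convergence of the kernels of $v\mapsto V_{x_j,Lr_j}(v)(\xi)$. ∎

It follows that the compact set $\mathcal K$ is invariant under conjugations as well as dilations. For $0<\eta\le1$, define
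$$
U_q(\eta):=\{(x,r)\mid 0<r\le\eta,\ \theta_q(\mathfrak k_{x,r})\le\eta\}.
$$

**Lemma 2.3.** *Given $q$ and $\eta$, there is $\eta'>0$ such that $(x,r)\in U_q(\eta')$, $d(x,y)\le2r$ and $0<t\le r$ imply $(y,t)\in U_q(\eta)$.*

*Proof.* By monotonicity we may take $t=r$. A sequence of counterexamples with $\eta'\to0$ would give, by Proposition 2.2, a subalgebra $\mathfrak k$ with $\theta_q(\mathfrak k)=0$ and a point $y\in Y_{\mathfrak k}$ with $\theta_q(\mathfrak k_y)\ge\eta$. This contradicts Lemma 2.1. ∎

## 3. The spine of a homogeneous model

Let $\mathfrak h\in\mathrm{Gr}$ be a graded subalgebra. Write $H=\exp\mathfrak h$, and let $N=\exp\mathfrak n(\mathfrak h)$ be its normalizer in $G$. The *spine* of $Y_{\mathfrak h}$ is the group
$$
S:=H\backslash N\subset Y_{\mathfrak h}.
$$
Part (1) below identifies it with the set where the pointwise homogeneous dimension is maximal. This identification, together with the resulting symmetries, is due to Chen, Chen and Li [CCL, Proposition 4.1].

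**Proposition 3.1.** *Put $q=\nu(\mathfrak h)$, $Q=Q(\mathfrak h)$ and $w=w(\mathfrak h)$. The following hold, with constants depending on $\mathfrak h$.*

1. *We have $S=\{y\mid\omega_i(y)=0\text{ for all }i<q\}$. The group $N$ acts on $Y_{\mathfrak h}$ by isometries that preserve $y\mapsto\mathfrak h_y$, and it is transitive on $S$.*
2. *A ball of radius $t$ in $S$ has Haar measure proportional to $t^Q$. On $S$, the function $d^{\,w}$ is comparable to a metric.*
3. *If $\mathfrak h$ is singular, then for all $\sigma\in S$ and $t>0$ there is $y$ with $d(y,\sigma)=\operatorname{dist}(y,S)=t$.*
4. *For all $y\in Y_{\mathfrak h}$ and $t>0$,*
$$
\theta_{q-1}(\mathfrak h_{y,t})\operatorname{dist}(y,S)\lesssim t,\qquad \operatorname{dist}(\mathfrak h_{y,t},\mathfrak h)\lesssim\frac{\operatorname{dist}(y,S)}{t}.
$$

*Proof.* (1) By Lemma 2.1, the lower components of $\omega(Hg)$ vanish exactly when $\operatorname{Ad}(g)^*\omega(\mathfrak h)=\omega(\mathfrak h)$, that is, when $g\in N$. An element $g_0\in N$ acts by $Hg\mapsto Hg_0g$, and this action has the stated properties.

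(2) The restriction of $d$ to $S$ is left-invariant and homogeneous under $\delta_t$. This gives the measure of balls. The dilations $\delta_{t^{1/w}}$ of $S$ have weights at least $1$. By [HS], $S$ carries a left-invariant metric that is homogeneous under these dilations. By homogeneity, that metric is comparable to $d^{\,w}$.

(3) Choose a point outside $S$ and move a nearest point of $S$ to $o$ by an element of $N$. Then dilate, and move $o$ to $\sigma$.

(4) Put $\lambda=\operatorname{dist}(y,S)$; we may assume $\lambda>0$. Using $N$ and a dilation, we obtain $\mathfrak h_{y,t}=\mathfrak h_{y',t/\lambda}$ for a point $y'$ in the compact set
$$
\{y'\mid d(y',o)=\operatorname{dist}(y',S)=1\}.
$$
By (1), $\sum_{i<q}|\omega_i(y')|^2$ is bounded below on this set. Hence $\theta_{q-1}(\mathfrak h_{y',\tau})\lesssim\tau$, which is the first estimate.

For the second, write $y=Hg_0g$ with $g_0\in N$ and $d_G(1,g)=\lambda$. Then $\mathfrak h_{y,t}=\operatorname{Ad}(\delta_{1/t}g)^{-1}\mathfrak h$. If $\lambda\le t$, then $|\log\delta_{1/t}g|\lesssim\lambda/t$, and the estimate follows. If $\lambda>t$, it is trivial. ∎

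**Lemma 3.1.** *On the compact set $\mathcal K_0$, the function $\nu$ is locally constant, $Q$ is upper semicontinuous, and $w$ is lower semicontinuous.*

*Proof.* The dimensions of the layers of a graded subspace are locally constant. The $i$-th layer of $\mathfrak n(\mathfrak h)$ is the kernel of the map $\mathfrak g_i\to\operatorname{Hom}(\mathfrak h,\mathfrak g/\mathfrak h)$, which depends continuously on $\mathfrak h$. Hence each $\dim\mathfrak s_i$ is upper semicontinuous. ∎

**Lemma 3.2.** *Let $\mathfrak k\in\mathcal K$. For a dense set of $y\in Y_{\mathfrak k}$, the limit $\lim_{t\to0}\mathfrak k_{y,t}$ is a regular element of $\mathcal K_0$.*

*Proof.* Let $q$ be the least index for which $\omega_q(\cdot)\not\equiv0$ on $Y_{\mathfrak k}$. By analyticity, $\omega_q(y)\ne0$ on a dense set. For such $y$, the limit $\mathfrak h$ belongs to $\mathcal K_0$ and has $\nu(\mathfrak h)=q$.

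For $g\in G$ we have $\operatorname{Ad}(g^{-1})\mathfrak k_{y,t}=\mathfrak k_{y\delta_tg,\,t}$. The forms of these subspaces have no components of weight below $q$. Letting $t\to0$, the same is true of $\operatorname{Ad}(g^{-1})\mathfrak h$. Lemma 2.1 shows that $\mathfrak h$ is regular. ∎

## 4. The obstruction carried by a spine

The following proposition gives the inclusion "$\subset$" in Theorem 1.1. Its proof uses only the metric convergence expressed by Proposition 2.2(1)–(2).

**Proposition 4.1.** *Let $\mathfrak h$ be a graded subalgebra such that $(Y_{\mathfrak h},o)$ is a pointed Gromov–Hausdorff limit of $(M,d/r_j,x_j)$, with $r_j\to0$. If $p\in\mathcal A(M)$, then $p\ge c(\mathfrak h)$. The inequality is strict if $\mathfrak h$ is singular.*

*Proof.* Let $D$ be an Ahlfors $p$-regular metric quasisymmetrically equivalent to $d$, with measure $\mu$. Since $M$ is connected, $p\ge1$. By quasisymmetry,
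$$
\mu(B(y,t))\approx(\operatorname{diam}_DB(y,t))^p .
$$
For each $y\in B(o,10)$, choose points $y_j\in M$ converging to $y$. Taking limits along a fixed free ultrafilter, define
$$
\varrho(y,t):=\lim_j\frac{\operatorname{diam}_DB(y_j,tr_j)}{\operatorname{diam}_DB(x_j,r_j)},\qquad 0<t\le1 .
$$
The following properties hold for finitely many points of $B(o,5)$. They come from additivity of $\mu$, quasisymmetry, and the triangle inequality for $D$.

- (a) If $d(y_i,y_l)>t_i+t_l$ for $i\ne l$, then $\sum_i\varrho(y_i,t_i)^p\lesssim1$.
- (b) If $t\approx t'$ and $d(y,y')\lesssim t$, then $\varrho(y,t)\approx\varrho(y',t')$.
- (c) If consecutive points of a chain $(y_i)$ are at distance less than $t$, and its endpoints are at distance at least $1/2$, then $\sum_i\varrho(y_i,t)\gtrsim1$.

Write $Q=Q(\mathfrak h)$ and $w=w(\mathfrak h)$. For $\varepsilon\le1/4$, let $F_\varepsilon$ be a maximal $\varepsilon$-separated subset of $S\cap\overline B(o,2)$. Then $\#F_\varepsilon\lesssim\varepsilon^{-Q}$.

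Choose $v\in\mathfrak s_w$ with $d(o,\exp v)=1$. For $\sigma\in S\cap B(o,1)$, consider the curve
$$
\gamma_\sigma(\tau)=\sigma\exp(\tau v),\qquad 0\le\tau\le1 .
$$
It satisfies $d(\gamma_\sigma(\tau),\gamma_\sigma(\tau'))=|\tau-\tau'|^{1/w}$. By connectedness and (c),
$$
\sum_{z\in F_\varepsilon:\ B(z,\varepsilon)\cap\gamma_\sigma\ne\varnothing}\varrho(z,2\varepsilon)\gtrsim1.\tag{4.1}
$$
If $\gamma_\sigma$ meets $B(z,\varepsilon)$, it spends time at least $\varepsilon^w$ in $B(z,2\varepsilon)$. The Haar measure of $S$ is right-invariant. Hence, for fixed $z$, the set of such $\sigma$ has measure $\lesssim\varepsilon^{Q-w}$.

Integrating (4.1) in $\sigma$ gives $\sum_{z}\varrho(z,2\varepsilon)\gtrsim\varepsilon^{w-Q}$. Hölder's inequality then yields
$$
\sum_{z\in F_\varepsilon}\varrho(z,2\varepsilon)^p\gtrsim\varepsilon^{pw-Q}.\tag{4.2}
$$
The left side is bounded, by (a) and (b). Letting $\varepsilon\to0$, we obtain $pw\ge Q$.

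Suppose now that $\mathfrak h$ is singular and $pw=Q$. For each $z\in F_\varepsilon$, Proposition 3.1(3) gives $z'$ with $d(z',z)=\operatorname{dist}(z',S)=\varepsilon/4$. Let $\varepsilon$ run through $4^{-1},\dots,4^{-\ell}$. All the pairs $(z',\varepsilon/20)$ together satisfy the separation hypothesis in (a). By (b) and (4.2), the sum of $\varrho(z',\varepsilon/20)^p$ over these pairs is $\gtrsim\ell$. For large $\ell$ this contradicts (a). ∎

## 5. Construction of Ahlfors regular metrics

In this section we fix $p$ with $p\ge c_{\rm reg}$ and $p>c_{\rm sing}$, and we put $q_0=\lfloor p\rfloor$.

### 5.1. The exponent function

**Lemma 5.1.** *There is a smooth function $\alpha:\mathrm{Gr}\to(0,\infty)$ such that*
$$
\alpha=\nu/p\qquad\text{on }\{\theta_{q_0}\le1/2\},\tag{5.1}
$$
*and*
$$
Q(\mathfrak h)/p<\alpha(\mathfrak h)<w(\mathfrak h)\qquad\text{whenever }\mathfrak h\in\mathcal K_0\text{ and }\nu(\mathfrak h)>p.\tag{5.2}
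$$

*Proof.* The set $\mathcal K_+=\{\mathfrak h\in\mathcal K_0\mid\nu(\mathfrak h)>p\}$ is compact, and $\theta_{q_0}=1$ on it. Its elements are singular, because $p\ge c_{\rm reg}$. Hence $Q/p<w$ on $\mathcal K_+$.

By Lemma 3.1, each point of $\mathcal K_+$ has a neighborhood in $\{\theta_{q_0}>1/2\}$ on which some positive constant satisfies (5.2). On $\mathrm{Gr}\setminus\mathcal K_+$, use the function $\nu/p$. A partition of unity combines these choices. ∎

Define
$$
\rho(x,r):=\exp\int_1^r\alpha(\mathfrak k_{x,t})\,\frac{dt}{t},\qquad r>0 .
$$
If $\alpha_-$ and $\alpha_+$ are the minimum and maximum of $\alpha$, then
$$
(t/r)^{\alpha_+}\le\frac{\rho(x,t)}{\rho(x,r)}\le(t/r)^{\alpha_-},\qquad 0<t\le r.\tag{5.3}
$$
For $d(x,y)\le r\le1$, Lemma 2.2 gives
$$
|\log\rho(x,r)-\log\rho(y,r)|\lesssim\int_r^1\frac{r\,dt}{t^2}\le1 .
$$
Together with (5.3), this shows that
$$
\rho(y,t)\approx\rho(x,r)\qquad\text{if }t\approx r\text{ and }d(x,y)\lesssim r\lesssim1.\tag{5.4}
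$$
In particular, for each $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for $r\le1$,
$$
\rho(z,t)\ge c_\varepsilon\,\rho(x,r)\qquad\text{if }t\ge\varepsilon r\text{ and }B(z,t)\cap\overline B(x,r)\ne\varnothing.\tag{5.5}
$$

### 5.2. Length and packing estimates

We call a pair $(x,r)$ *$C$-controlled* if it has the following two properties.

**(L)** If finitely many balls $B(z_i,t_i)$ cover a path from $x$ to a point at distance $r$ from $x$, then $\sum_i\rho(z_i,t_i)\ge C^{-1}\rho(x,r)$.

**(P)** If finitely many balls $B(z_i,t_i)$, with $z_i\in B(x,r)$ and $t_i\le r$, are pairwise disjoint, then $\sum_i\rho(z_i,t_i)^p\le C\rho(x,r)^p$.

In proving (L), we always stop the path when it first reaches distance $r$, and we discard the balls that miss it.

**Lemma 5.2.** *There are $\eta_{q_0},C_{q_0}>0$ such that each $(x,r)\in U_{q_0}(\eta_{q_0})$ is $C_{q_0}$-controlled and satisfies*
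$$
\frac{\rho(y,t)^p}{\rho(x,r)^p}\approx\frac{|B(y,t)|}{|B(x,r)|}\qquad\text{for }d(x,y)\le2r,\ 0<t\le r.\tag{5.6}
$$

*Proof.* By Lemma 2.3, we can choose $\eta_{q_0}$ so that $\theta_{q_0}(\mathfrak k_{y,t})\le1/2$ in the stated range. Then (2.1) and (5.1) give
$$
\frac{\rho(y,t)^p}{\rho(y,r)^p}=\frac{\Lambda(y,t)}{\Lambda(y,r)} .
$$
This implies (5.6), and (P) follows by adding volumes.

The bound on $\theta_{q_0}(\mathfrak k_{y,r})$ also gives $\Lambda(y,t)\ge\frac12(t/r)^{q_0}\Lambda(y,r)$. Since $q_0\le p$, we obtain
$$
\rho(y,t)\gtrsim(t/r)\,\rho(x,r).
$$
In (L), either some $t_i\ge r$ and (5.5) applies, or this estimate applies to every ball. In the second case we conclude from $\sum_i2t_i\ge r$. ∎

The next lemma is the step at which the spine enters.

**Lemma 5.3.** *Let $q>q_0$ be an integer and let $0<\eta\le1$. There are $\eta'\in(0,\eta]$ and $\varepsilon_0>0$ with the following property. For each $(x,r)\in U_q(\eta')$, there is $\varepsilon\in[\varepsilon_0,1/10]$ for which the set*
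$$
Z:=\{y\in\overline B(x,r)\mid\theta_{q-1}(\mathfrak k_{y,\varepsilon r})>\eta\}
$$
*satisfies:*

1. *each $\varepsilon r$-separated set $F\subset Z$ has $\sum_{y\in F}\rho(y,\varepsilon r)^p\le\frac12\rho(x,r)^p$;*
2. *each path in $Z$ from $x$ to a point at distance $r$ contains a $4\varepsilon r$-separated set $F$ with $\sum_{y\in F}\rho(y,\varepsilon r)\ge\rho(x,r)$.*

*Proof.* Otherwise there are $(x_j,r_j)\in U_q(1/j)$ for which no $\varepsilon\in[1/j,1/10]$ works. Pass to a subsequence with $\mathfrak k_{x_j,r_j}\to\mathfrak k$; then $\theta_q(\mathfrak k)=0$. Take the maps $\phi_j$ of Proposition 2.2, with $R=1$. We will find one $\varepsilon$ that works for all large $j$, which is a contradiction.

For fixed $\varepsilon$ and large $j$, the set $Z=Z_j$ satisfies
$$
\phi_j(Z_j)\subset Z^\varepsilon:=\{y\in\overline B(o,2)\mid\theta_{q-1}(\mathfrak k_{y,\varepsilon})\ge\eta/2\}.
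$$
By Lemma 2.1,
$$
\theta_{q-1}(\mathfrak k_{y,\varepsilon})^2=\frac{|\omega_q(\mathfrak k)|^2}{|\omega_q(\mathfrak k)|^2+\sum_{i<q}\varepsilon^{2(i-q)}|\omega_i(y)|^2}.
$$

*Case 1: the function $\sum_{i<q}|\omega_i(y)|^2$ has no zero in $\overline B(o,2)$.* It then has a positive minimum on that ball, so $Z^\varepsilon$ is empty for small $\varepsilon$. Both assertions are vacuous.

*Case 2: it vanishes at some $y_0\in\overline B(o,2)$.* Then $\mathfrak h=\mathfrak k_{y_0}$ belongs to $\mathcal K_0$, and $\nu(\mathfrak h)=q>p$. Identify $Y_{\mathfrak k}$ with $Y_{\mathfrak h}$ by moving the base point to $y_0$. Let $S$ be the spine, and write $Q=Q(\mathfrak h)$, $w=w(\mathfrak h)$.

In the rest of the proof, constants may depend on $\mathfrak h$ and $\eta$, but not on $\varepsilon$. We take $\varepsilon$ small first and then $j$ large.

By Proposition 3.1(4), there is $A$ such that every $y\in Z^\varepsilon$ satisfies
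$$
\operatorname{dist}(y,S)\le A\varepsilon,\qquad \int_\varepsilon^1|\alpha(\mathfrak h_{y,t})-\alpha(\mathfrak h)|\,\frac{dt}{t}\lesssim\int_\varepsilon^1\frac{\varepsilon\,dt}{t^2}\le1 .
$$
By Proposition 2.2(3), $\mathfrak k_{y,tr_j}$ is uniformly close to $\mathfrak h_{\phi_j(y),t}$ for $t\in[\varepsilon,1]$ and large $j$. With (5.4), this yields
$$
\rho(y,\varepsilon r_j)\approx\varepsilon^{\alpha(\mathfrak h)}\rho(x_j,r_j),\qquad y\in Z_j.\tag{5.7}
$$

For (1), the set $\phi_j(F)$ is $\varepsilon/2$-separated. By Proposition 3.1(2), $Z^\varepsilon$ is covered by $\lesssim\varepsilon^{-Q}$ balls of radius $(A+1)\varepsilon$ centered on $S$. Each of these balls is similar to $B(y_0,A+1)$, so it contains boundedly many points of $\phi_j(F)$. Thus
$$
\sum_{y\in F}\rho(y,\varepsilon r_j)^p\lesssim\varepsilon^{p\alpha(\mathfrak h)-Q}\rho(x_j,r_j)^p .
$$

For (2), let $F$ be a maximal $4\varepsilon r_j$-separated subset of the path. By connectedness, $F$ contains a chain of distinct points with steps less than $8\varepsilon r_j$, whose endpoints are within $4\varepsilon r_j$ of those of the path. Apply $\phi_j$ and move each point to a nearest point of $S$. The resulting chain has steps at most $(9+2A)\varepsilon$, and its endpoints are at distance at least $1/2$. Since $d^{\,w}$ is comparable to a metric on $S$, we get $\#F\gtrsim\varepsilon^{-w}$. Hence
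$$
\sum_{y\in F}\rho(y,\varepsilon r_j)\gtrsim\varepsilon^{\alpha(\mathfrak h)-w}\rho(x_j,r_j).
$$

By (5.2), $p\alpha(\mathfrak h)-Q>0$ and $\alpha(\mathfrak h)-w<0$. Therefore both assertions hold once $\varepsilon$ is small enough. ∎

**Proposition 5.1.** *There is $C$ such that every pair $(x,r)$ with $0<r\le1$ is $C$-controlled.*

*Proof.* We show by induction on $q\ge q_0$ that there are $\eta_q,C_q$ for which all pairs in $U_q(\eta_q)$ are $C_q$-controlled. Lemma 5.2 is the first step.

Let $q>q_0$, and apply Lemma 5.3 with $\eta=\eta_{q-1}$ to obtain $\eta'$ and $\varepsilon_0$. By Lemma 2.3, choose $\eta_q$ so that, for every $(x_*,r_*)\in U_q(\eta_q)$, the family
$$
\mathcal D:=\{(x,r)\mid r>0,\ d(x,x_*)+2r\le2r_*\}
$$
lies in $U_q(\eta')$. This family contains $(x_*,r_*)$.

For $(x,r)\in\mathcal D$, let $\varepsilon$ and $Z$ be given by Lemma 5.3. If $y\in\overline B(x,r)$, then $(y,\varepsilon r)\in\mathcal D$. If in addition $y\notin Z$, then $(y,\varepsilon r)\in U_{q-1}(\eta_{q-1})$, so this pair is $C_{q-1}$-controlled.

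We prove (P) and (L) on $\mathcal D$ by a second induction, on an integer $\ell$ such that all the radii satisfy $t_i>10^{-\ell}r$. For $\ell=0$, (P) is vacuous and (L) follows from (5.5). Passing from $(x,r)$ to $(y,\varepsilon r)$ lowers $\ell$ by at least one.

*Property (P).* By doubling and (5.4), the balls with $t_i>\varepsilon r$ contribute $\lesssim\rho(x,r)^p$. Let $F$ be a maximal $\varepsilon r$-separated subset of $B(x,r)$; its cardinality is bounded in terms of $\varepsilon_0$. Assign each remaining ball to a point $y\in F$ with $z_i\in B(y,\varepsilon r)$.

The balls assigned to $F\setminus Z$ contribute $\lesssim C_{q-1}\rho(x,r)^p$. By the induction on $\ell$ and Lemma 5.3(1), those assigned to $F\cap Z$ contribute at most $\frac12C_q\rho(x,r)^p$. The total is at most
$$
\big(C'+\tfrac12C_q\big)\rho(x,r)^p,
$$
where $C'$ does not depend on $\ell$ or $C_q$. It suffices to take $C_q\ge2C'$.

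*Property (L).* If some $t_i\ge\varepsilon_0r$, use (5.5). Assume therefore that all $t_i<\varepsilon_0r$. The path has diameter at least $r$. Hence each of its points $y$ begins a subpath $\gamma_y\subset\overline B(y,\varepsilon r)$, possibly traversed backwards, that reaches distance $\varepsilon r$ from $y$.

If some point $y$ of the path is outside $Z$, then
$$
\sum_i\rho(z_i,t_i)\ge C_{q-1}^{-1}\rho(y,\varepsilon r)\gtrsim\rho(x,r),
$$
which suffices when $C_q$ is large.

Otherwise take $F$ from Lemma 5.3(2). No ball meets two of the subpaths $\gamma_y$, $y\in F$. The induction on $\ell$ gives
$$
\sum_i\rho(z_i,t_i)\ge C_q^{-1}\sum_{y\in F}\rho(y,\varepsilon r)\ge C_q^{-1}\rho(x,r).
$$

This completes both inductions. For $q\ge ns$ we have $\theta_q\equiv0$, so all pairs with sufficiently small $r$ are uniformly controlled. The remaining radii follow from doubling and (5.3). ∎

### 5.3. Proof of Theorem 1.1

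To bound the measure of balls from below, we need one more lemma.

**Lemma 5.4.** *There is $b\in(0,1/4]$ such that, for all $x\in M$ and $r\le1$, some $y\in B(x,r/2)$ satisfies $(y,br)\in U_{q_0}(\eta_{q_0})$.*

*Proof.* Suppose that the assertion fails at $(x_j,r_j)$ with $b=j^{-2}$. Pass to a subsequence with $\mathfrak k_{x_j,r_j/j}\to\mathfrak k\in\mathcal K$.

Every regular $\mathfrak h\in\mathcal K_0$ has $\nu(\mathfrak h)\le q_0$. By Lemma 3.2, there are $y\in B(o,1/2)$ and $t>0$ with $\theta_{q_0}(\mathfrak k_{y,t})<\eta_{q_0}$. Proposition 2.2 then gives points $y_j\in B(x_j,r_j/2)$ with $(y_j,tr_j/j)\in U_{q_0}(\eta_{q_0})$ for large $j$. By monotonicity, $(y_j,r_j/j^2)$ belongs to the same set. This is a contradiction. ∎

*Proof of Theorem 1.1.* In view of Proposition 4.1, it remains to show that $p\in\mathcal A(M)$.

**Step 1. The metric.** Put $\rho(x,0)=0$, and define
$$
D(x,y):=\inf\sum_i\big[\rho(x_{i-1},d(x_{i-1},x_i))+\rho(x_i,d(x_{i-1},x_i))\big],
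$$
where the infimum is over finite chains from $x$ to $y$. This function is symmetric and satisfies the triangle inequality.

Join the consecutive points of a chain by geodesics. The resulting path is covered by the balls $B(x_{i-1},2d(x_{i-1},x_i))$. Property (L) bounds $D$ from below, and the one-step chain bounds it from above. Thus
$$
D(x,y)\approx\rho(x,d(x,y)).\tag{5.8}
$$
So $D$ is a metric, and by (5.3) it is quasisymmetrically equivalent to $d$.

**Step 2. The measure.** For small $\lambda>0$, let $F_\lambda$ be a maximal $\lambda$-separated subset of $(M,D)$. For $z\in F_\lambda$, define $t_z$ by $\rho(z,t_z)=\lambda$. These radii tend to zero uniformly with $\lambda$. By (5.3) and (5.8), there is $C_0$ such that the balls $B(z,t_z/C_0)$ are disjoint and the balls $B(z,C_0t_z)$ cover $M$.

Fix $B(x,r)$ with $r\le1$, and let $\lambda$ be small. Property (P) gives
$$
\lambda^p\,\#(F_\lambda\cap B(x,r))\lesssim\rho(x,r)^p .
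$$
Take $y$ from Lemma 5.4. The balls $B(z,C_0t_z)$ with $z\in F_\lambda\cap B(y,br)$ cover $B(y,br/2)$. By (5.6), each has volume $\lesssim|B(y,br)|\,\lambda^p/\rho(y,br)^p$. Hence
$$
\lambda^p\,\#(F_\lambda\cap\overline B(x,3r/4))\gtrsim\rho(y,br)^p\approx\rho(x,r)^p .
$$

Let $\mu$ be a weak limit, as $\lambda\to0$, of $\lambda^p$ times the counting measure on $F_\lambda$. The two estimates give
$$
\mu(B(x,r))\approx\rho(x,r)^p .
$$
By (5.3) and (5.8), the metric $D$ is Ahlfors $p$-regular with measure $\mu$. ∎

## 6. The Loewner property and applications

### 6.1. Proof of Theorem 1.2

*Necessity.* Let $D$ be an Ahlfors $p$-regular $p$-Loewner metric quasisymmetrically equivalent to $d$. Theorem 1.1 gives $c_{\rm sing}<p$ and $c_{\rm reg}\le p$.

Let $\mathfrak h=\lim\mathfrak k_{x_j,r_j}$ be regular. A subsequence of the pointed spaces
$$
\big(M,\ D/\operatorname{diam}_DB(x_j,r_j),\ x_j\big),
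$$
with normalized measures, converges to an Ahlfors $p$-regular space quasisymmetric to $Y_{\mathfrak h}$; see [MT, Chapter 6].

The space $(M,D)$ supports a $p$-Poincaré inequality [HK], and this inequality passes to the limit [Ke]. The limit therefore contains a curve family of positive $p$-modulus. By Tyson's theorem [Ty], every quasisymmetric image of such a space has Hausdorff dimension at least $p$. The Carnot group $Y_{\mathfrak h}$ has Hausdorff dimension $c(\mathfrak h)$, so $c(\mathfrak h)=p$.

*Sufficiency.* We use the metric $D$ and the measure $\mu$ of Section 5.3. Here $p\ge n\ge2$. Let $p'$ be the conjugate exponent.

Let $q$ be the least index for which $\omega_{x,q}\ne0$ at some $x\in M$. The nilpotent approximation at such a point has $\nu=q$. It is regular by Lemma 2.1, since no element of $\mathcal K$ has a component of weight below $q$. Thus $q=p$, and
$$
t\mapsto\Lambda(x,t)/t^p\quad\text{is nondecreasing for every }x.\tag{6.1}
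$$

**Step 1. A potential function.** Let $E,F$ be disjoint nondegenerate continua. Let $f\in L^p(\mu)$ be admissible, with respect to $D$-length, for the curves joining them. We must bound $\int f^p\,d\mu$ from below.

We use the chain construction of [HK]. By the Vitali–Carathéodory theorem, we may assume that $f$ is the increasing limit of positive continuous functions $f_l$. For some $l$, every chain from $E$ to $F$ with $D$-steps at most $1/l$ satisfies
$$
\sum_if_l(x_{i-1})D(x_{i-1},x_i)\ge\tfrac12 .
$$
Indeed, if this failed for every $l$, the offending chains would have bounded length. A subsequence would converge to a curve $\gamma$ from $E$ to $F$ with $\int_\gamma f\le1/2$, contrary to admissibility.

Fix this $l$. Let $u(x)$ be the infimum of these sums over such chains from $E$ to $x$, truncated at $1/2$. Then $u=0$ on $E$, $u=1/2$ on $F$, and
$$
|u(x)-u(y)|\le\max\{f_l(x),f_l(y)\}\,D(x,y)\qquad\text{if }D(x,y)\le1/l .
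$$

**Step 2. A scale-free oscillation estimate.** We claim that every $d$-ball $B=B(x,r)$ with $r\le4$ satisfies
$$
\frac1{|B|}\int_B|u-u_B|\lesssim\Big(\int_{2B}f^p\,d\mu\Big)^{1/p}.\tag{6.2}
$$

For $z\in F_\lambda$, put $B_z=B(z,2C_0t_z)$. By (5.3) and (5.4), intersecting balls $B_z$ have comparable radii. Hence these balls have bounded overlap. Also $\mu(B_z)\approx\lambda^p$.

Choose a subordinate partition of unity $(\chi_z)$ with $d$-Lipschitz constants $\lesssim1/t_z$, and put $u_\lambda=\sum_zu(z)\chi_z$. Then $u_\lambda\to u$ uniformly. For small $\lambda$,
$$
|Xu_\lambda|\lesssim\lambda f_l(z)/t_z\qquad\text{on }B_z .
$$
Sum over the balls $B_z$ that meet $B$; for small $\lambda$ they lie in $2B$. Hölder's inequality gives
$$
\int_B|Xu_\lambda|\lesssim\Big(\sum_z\lambda^pf_l(z)^p\Big)^{1/p}\Big(\sum_z|B_z|\Big(\frac{|B_z|}{t_z^p}\Big)^{p'-1}\Big)^{1/p'} .
$$
The first factor is $\lesssim(\int_{2B}f^p\,d\mu)^{1/p}$. By (6.1), $|B_z|/t_z^p\lesssim|B|/r^p$, so the second factor is $\lesssim|B|/r$. Applying Proposition 2.1(3) and letting $\lambda\to0$ proves (6.2).

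**Step 3. The modulus bound.** Let $r$ be the smaller of the $d$-diameters of $E$ and $F$. By quasisymmetry, a bound on their relative distance for $D$ gives $d(E,F)\le\Delta r$, where $\Delta$ depends only on that bound.

Choose points $x_E\in E$ and $x_F\in F$ realizing $d(E,F)$. Put
$$
E'=E\cap\overline B(x_E,r/2),\qquad F'=F\cap\overline B(x_F,r/2).
$$
By connectedness, the diameters of any family of balls covering $E'$ or $F'$ sum to at least $r/2$. Both sets lie in $B_0=B(x_E,R)$, where $R=\min\{(\Delta+1)r,2\}$. On one of them, say $E'$, we have $|u-u_{B_0}|\ge1/4$.

For $x\in E'$, a telescoping sum and (6.2) give
$$
1\lesssim\sum_{i\ge0}\Big(\int_{B(x,2^{2-i}R)}f^p\,d\mu\Big)^{1/p}.
$$
Hence some radius $\tau_x\le4R$ satisfies $\int_{B(x,\tau_x)}f^p\,d\mu\gtrsim\tau_x/R$. The $5r$-covering lemma now yields
$$
\int_Mf^p\,d\mu\gtrsim\frac rR\ge\frac1{\Delta+1}.
$$
This is the Loewner condition. ∎

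### 6.2. Proofs of the corollaries and verification of the examples

*Proof of Corollary 1.1.* The only two-dimensional Carnot group is $\mathbb R^2$, so $c_{\rm reg}=2$. A singular $\mathfrak h$ has a one-dimensional spine, so $c(\mathfrak h)=1$. By Theorem 1.1, $d$ is quasisymmetrically equivalent to an Ahlfors $2$-regular metric.

Proposition 2.1(2) shows that $(M,d)$ is linearly locally contractible, and this property is preserved by quasisymmetries. A closed metric surface that is Ahlfors $2$-regular and linearly locally contractible is quasisymmetric to a Riemannian surface. This is due to Bonk and Kleiner [BK1] for the sphere, and to Geyer–Wildrick [GW] and Ikonen [Ik] in general. ∎

*Proof of Corollary 1.2.* Each $\mathfrak k_{x,r}\cap\mathfrak g_1$ has codimension two in $\mathfrak g_1$. A regular model is therefore a three-dimensional Carnot group whose first layer has dimension at most two. It must be the Heisenberg group, so $c_{\rm reg}=4$.

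The tangent cone at a Martinet point is the Martinet space, generated by $\partial_1$ and $\partial_2+x_1^2\partial_3$; see [Be]. By Proposition 3.1(1), its spine is the plane $\{x_1=0\}$, with weights $1$ and $3$. This is a singular model with $c=4$, so Proposition 4.1 gives $4\notin\mathcal A(M)$. By Theorem 1.1, an attained conformal dimension would equal $c_{\rm reg}=4$. ∎

*Verification of Examples 1.1–1.3.* Let $\Sigma$ be the singular set, and put $\tau(x)=d(x,\Sigma)$. In the three examples, let $(q_-,q_+)$ be $(4,5)$, $(3,1+a_1+a_2)$ and $(4,6)$, respectively. Computing the commutators gives
$$
\omega_{x,q}=0\ \ (q<q_-),\qquad|\omega_{x,q_-}|\approx\tau(x)^{q_+-q_-},\qquad|\omega_{x,q}|\lesssim\tau(x)^{q_+-q}\ \ (q_-\le q\le q_+),
$$
and $\omega_{x,q_+}\ne0$ on $\Sigma$.

Let $\mathfrak h=\lim\mathfrak k_{x_j,r_j}$ be graded. If $\tau(x_j)/r_j\to\infty$ along a subsequence, then $\nu(\mathfrak h)=q_-$, and $\mathfrak h$ is regular by Lemma 2.1. Otherwise Proposition 2.2(3) shows that $\mathfrak h$ is conjugate to a nilpotent approximation at a point of $\Sigma$. By Lemma 2.1, the two are equal.

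The spines of these approximations have weights $(1,3)$, $(a_1,a_2)$ and $(4)$, respectively. Hence $c_{\rm reg}=q_-$, while $c_{\rm sing}$ equals $4$, $1+a_2/a_1$ and $1$. Theorems 1.1 and 1.2 give the assertions. ∎

*Verification of Example 1.4.* At every point, $\omega_{x,3}$ or $\omega_{x,4}$ is nonzero. Thus each $\mathfrak h\in\mathcal K_0$ has $\nu(\mathfrak h)\in\{3,4\}$.

If $\nu(\mathfrak h)=3$, the model is $\mathbb R^3$. If $\nu(\mathfrak h)=4$, the base points subconverge to a point $x$ with $\sin x_1=0$, and $\omega(\mathfrak h)$ is proportional to $\omega_{x,4}$. The model is then the nilpotent approximation at $x$, which is the Heisenberg group.

Both models occur, and both are regular. Theorem 1.1 gives $\mathcal A(M)=[4,\infty)$, and Theorem 1.2 excludes Loewner metrics. ∎

## References

[Ac] C. Ackermann, An approach to studying quasiconformal mappings on generalized Grushin planes, *Ann. Acad. Sci. Fenn. Math.* 40 (2015), 305–320.

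[ALN] G. Antonelli, E. Le Donne, S. Nicolussi Golo, Lipschitz Carnot–Carathéodory structures and their limits, *J. Dyn. Control Syst.* 29 (2023).

[AE1] R. Anttila, S. Eriksson-Bique, On constructions of fractal spaces using replacement and the combinatorial Loewner property, arXiv:2406.08062.

[AE2] R. Anttila, S. Eriksson-Bique, Cartesian products of Sierpiński carpets do not attain their conformal dimension, arXiv:2604.19600.

[AER] R. Anttila, S. Eriksson-Bique, L. Rainio, Conformal dimension and its attainment on self-similar Laakso-type fractal spaces, arXiv:2601.14241.

[Be] A. Bellaïche, The tangent space in sub-Riemannian geometry, in *Sub-Riemannian Geometry*, Progr. Math. 144, Birkhäuser, 1996, 1–78.

[BK1] M. Bonk, B. Kleiner, Quasisymmetric parametrizations of two-dimensional metric spheres, *Invent. Math.* 150 (2002), 127–183.

[BK2] M. Bonk, B. Kleiner, Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary, *Geom. Topol.* 9 (2005), 219–246.

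[BP] M. Bourdon, H. Pajot, Cohomologie $\ell_p$ et espaces de Besov, *J. Reine Angew. Math.* 558 (2003), 85–108.

[CP] M. Carrasco Piaggio, On the conformal gauge of a compact metric space, *Ann. Sci. Éc. Norm. Supér.* 46 (2013), 495–548.

[CCL] H. Chen, H.-G. Chen, J.-N. Li, Critical Sobolev inequalities and global extremals for homogeneous Hörmander vector fields on $\mathbb R^n$, arXiv:2506.16125.

[CJQ] H. Chen, H. Jiao, H. Qiu, Non-attainment of the Ahlfors regular conformal dimension of the Sierpiński carpet, arXiv:2612.23835.

[GW] L. Geyer, K. Wildrick, Quantitative quasisymmetric uniformization of compact surfaces, *Proc. Amer. Math. Soc.* 146 (2018), 281–293.

[GJ] R. Ghezzi, F. Jean, Hausdorff volume in non equiregular sub-Riemannian manifolds, *Nonlinear Anal.* 126 (2015), 345–377.

[HS] W. Hebisch, A. Sikora, A smooth subadditive homogeneous norm on a homogeneous group, *Studia Math.* 96 (1990), 231–236.

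[HK] J. Heinonen, P. Koskela, Quasiconformal maps in metric spaces with controlled geometry, *Acta Math.* 181 (1998), 1–61.

[Ik] T. Ikonen, Uniformization of metric surfaces using isothermal coordinates, *Ann. Fenn. Math.* 47 (2022), 155–180.

[Je] D. Jerison, The Poincaré inequality for vector fields satisfying Hörmander's condition, *Duke Math. J.* 53 (1986), 503–523.

[Ke] S. Keith, Modulus and the Poincaré inequality on metric measure spaces, *Math. Z.* 245 (2003), 255–292.

[KL] S. Keith, T. Laakso, Conformal Assouad dimension and modulus, *Geom. Funct. Anal.* 14 (2004), 1278–1321.

[MT] J. Mackay, J. Tyson, *Conformal Dimension: Theory and Application*, Univ. Lecture Ser. 54, Amer. Math. Soc., 2010.

[Me] W. Meyerson, The Grushin plane and quasiconformal Jacobians, arXiv:1112.0078.

[Mo] O. Mohsen, Tangent groupoid and tangent cones in sub-Riemannian geometry, arXiv:2212.01652.

[NSW] A. Nagel, E. M. Stein, S. Wainger, Balls and metrics defined by vector fields I: Basic properties, *Acta Math.* 155 (1985), 103–147.

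[Pa] P. Pansu, Dimension conforme et sphère à l'infini des variétés à courbure négative, *Ann. Acad. Sci. Fenn. Ser. A I Math.* 14 (1989), 177–212.

[Ro] M. Romney, Conformal Grushin spaces, *Conform. Geom. Dyn.* 20 (2016), 97–115.

[St] B. Street, Multi-parameter Carnot–Carathéodory balls and the theorem of Frobenius, *Rev. Mat. Iberoam.* 27 (2011), 645–732.

[Ty] J. Tyson, Quasiconformality and quasisymmetry in metric measure spaces, *Ann. Acad. Sci. Fenn. Math.* 23 (1998), 525–548.

[Wu] J.-M. Wu, Geometry of Grushin spaces, *Illinois J. Math.* 59 (2015), 21–41.
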